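\documentclass{amsart}
\usepackage{amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\kk}{\Bbbk}
\newcommand{\Sk}{\mathbb L}
\newcommand{\A}{\mathcal A}
\newcommand{\En}{\mathcal E}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\crit}{\mathrm{crit}}
\newcommand{\inn}{\mathrm{in}}

\begin{document}

\title{Quantum cohomology and the skeleton of a divisor complement}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $D=\bigcup D_j$ be a simple crossings divisor in a closed monotone symplectic manifold $M$, with $2c_1(M)=\sum\lambda_j[D_j]$ and $\lambda_j>0$. We prove that the relative symplectic cohomology of the skeleton of $M\setminus D$ is the summand of quantum cohomology on which all classes $[D_j]$ with $\lambda_j>2$ are nilpotent. This is the answer conjectured by Borman, Sheridan and Varolgunes.

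We also locate the other summands. Every primitive idempotent has a superheavy level set of the Liouville radius, and the level is determined by the eigenvalues of the classes $[D_j]$. The proof finds the leading term of multiplication by $[D_j]$, using an almost complex structure of bundle type near $D_j$ and an index estimate.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of main results}

This paper identifies the part of the quantum cohomology of a closed monotone symplectic manifold that is carried by the skeleton of a divisor complement. The problem comes from Borman, Sheridan and Varolgunes \cite{BSV}, who treated it under an inequality on the divisor and conjectured the general answer. Our method is suggested by the split symplectic homology of Diogo and Lisi \cite{DL}. One takes an almost complex structure of bundle type near the divisor, separates the horizontal and vertical parts of a curve, and uses monotonicity to discard all but the simplest configurations. We apply this to multiplication by a divisor class, rather than to the differential.

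Let $(M^{2n},\omega)$ be closed and connected, with $[\omega]=2\kappa c_1(M)$ and $\kappa>0$. Let $D=D_1\cup\dots\cup D_N$ be an orthogonal simple crossings symplectic divisor, with each $D_j$ connected, such that
\[
2c_1(M)=\sum_j\lambda_j[D_j],\qquad \lambda_j>0 .
\]
The complement $X=M\setminus D$ has a Liouville form, with skeleton $\Sk$. The Liouville flow defines a continuous radius $\rho\colon M\to[0,1]$, with $\rho^{-1}(0)=\Sk$ and $\rho^{-1}(1)=D$. Write $K_\sigma=\{\rho\le\sigma\}$.

Let $\Lambda$ be the Novikov field over an algebraically closed field $\kk$ of any characteristic, and let $QH=QH^*(M;\Lambda)$. To a primitive idempotent $e$ we attach the number
\begin{equation}\label{E:sigma}
\sigma(e)=\max\Big(\{0\}\cup\big\{1-2/\lambda_j : [D_j]\text{ is invertible on }e*QH\big\}\Big).
\end{equation}
The sum of the $e*QH$ with $\sigma(e)=0$ is denoted by $QH_\crit$. It is the common generalized kernel of the classes $[D_j]$ with $\lambda_j>2$.

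It is shown in \cite{BSV} that $K_\sigma$ carries all of $QH$ when $\sigma$ exceeds both $0$ and every $1-2/\lambda_j$. This covers all neighbourhoods of the skeleton if $\lambda_j\le2$ for all $j$, which is Hypothesis A of that paper. Following suggestions of Pomerleano and Seidel, the authors conjecture that in general the skeleton retains exactly $QH_\crit$. Tonkonog and Varolgunes \cite{TV} had studied the Calabi--Yau analogue, and Mak, Sun and Varolgunes \cite{MSV} related such questions to heaviness. When some $\lambda_j>2$, the closest results known to us concern smooth divisors, as in \cite{DL}. They include the work of Eliashberg and Polterovich on the quadric surface \cite{ElP} and Kawamoto's comparison of spectral invariants \cite{Kaw}. The form of the answer goes back to the computations of Ritter \cite{Rit} and Venkatesh \cite{Ven} for negative line bundles.

Section \ref{S:setup} describes the geometry near $D$, and Section \ref{S:complex} recalls the Floer groups. Section \ref{S:low} studies moduli spaces of low energy, and Section \ref{S:lift} contains the estimates for the divisor classes. From these we obtain two main results, both proved in Section \ref{S:proofs}. The first computes the relative symplectic cohomology $SH_M$ of Varolgunes \cite{Var}.

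\begin{theorem}\label{T:SH}
For every $\sigma\in[0,1]$, the restriction map $QH\to SH_M(K_\sigma;\Lambda)$ is surjective, and its kernel is the sum of the $e*QH$ with $\sigma(e)>\sigma$. In particular,
\[
SH_M(\Sk;\Lambda)\cong QH_\crit .
\]
\end{theorem}

The conjecture is also formulated in \cite{BSV} through a completion of the deformed symplectic cochain complex of $X$ and its spectral sequence. We work with relative symplectic cohomology throughout, and do not discuss that model.

Theorem \ref{T:SH} follows from a bound on the spectral invariants $c(e,\cdot)$, which is our second result.

\begin{theorem}\label{T:heavy}
There is a constant $C$ such that, for every primitive idempotent $e$ and every smooth $H\colon M\to\R$,
\[
c(e,H)\le\max_{\{\rho=\sigma(e)\}}H+C .
\]
In particular, $\{\rho=\sigma(e)\}$ is $e$-superheavy.
\end{theorem}

Superheavy sets are stably non-displaceable and meet all heavy sets \cite{EP}, so we get the following.

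\begin{corollary}
\begin{enumerate}[(i)]
\item The skeleton is $e$-superheavy if $\sigma(e)=0$, and is not $e$-heavy otherwise.
\item If one prime divides all the classes $[D_j]\in H^2(M;\Z)$ with $\lambda_j>2$, then $\Sk$ is stably non-displaceable.
\item If $\Sk$ is stably displaceable, then the classes $[D_j]$ with $\lambda_j>2$ generate the unit ideal of $QH$, in every characteristic.
\end{enumerate}
\end{corollary}

Part (iii) should be compared with the invertibility of the hyperplane class proved by Biran and Jerby \cite{BJ}. As an example, let $D$ be a smooth quadric in $\C P^n$, $n\ge2$. In characteristic $2$ the skeleton $\R P^n$ carries all of $QH$. In other characteristics, all of $QH$ sits at the level $1-2/(n+1)$.

The mechanism behind both theorems is Proposition \ref{P:lift}. Roughly, on the part of $M$ that flows into $D_j$, at symplectic distance $r$ from it, $[D_j]$ acts as $T^r$ times a unit. The unit is a local version of Seidel's invertible element \cite{Sei}. Related leading-term computations appear in McDuff--Tolman \cite{MT} for global circle actions, and in Ganatra--Pomerleano \cite{GP} close to the divisor.

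\section{Set--up}\label{S:setup}

\subsection{The divisor}
Put $a_j=\kappa\lambda_j$. We fix the following standard data; see \cite{McL,MTZ,BSV}.
\begin{enumerate}[(D1)]
\item A closed neighbourhood $U_j$ of $D_j$, identified with the disc bundle $\{r_j\le R\}$ of a Hermitian line bundle over $D_j$. Here $r_j=\pi|v|^2$ and $\omega=\pi_j^*\omega+d(r_j\theta_j)$, where $\pi_j$ is the projection and $\theta_j$ is a connection form of period $1$.
\item For $i\ne j$, the set $D_i\cap U_j$ is a union of fibres, and $\{r_i,r_j\}=0$ on $U_i\cap U_j$. Some compatible almost complex structure preserves all the $TD_i$.
\item A primitive $\vartheta$ of $\omega$ on $X$, whose Liouville field $Z$ satisfies $Zr_j=r_j-a_j$ on $U_j\cap X$.
\end{enumerate}
By Stokes' theorem, a surface $u$ with boundary in $X$ satisfies
\begin{equation}\label{E:stokes}
\int u^*\omega=\int_{\partial u}\vartheta+\iota(u),\qquad \iota(u):=\sum_j a_j\,(u\cdot D_j).
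\end{equation}

Call a tame almost complex structure \emph{adapted} if it preserves all the $TD_i$. Restrict the structure of (D2) to $D_j$, lift it horizontally to $U_j$, and use the standard complex structure in the fibres. The result is said to be of \emph{bundle type} on $U_j$. We shrink $R$ so that $R<2\kappa$ and so that the forms $\pi_j^*\omega+s\,d\theta_j$, $0\le s\le R$, tame the horizontal part. Adapted structures can be patched with partitions of unity, by means of the Cayley transform. Hence, for each $j$, there is an adapted structure on $M$ that is of bundle type on $U_j$.

\subsection{The Liouville radius}
Let $\Phi_\tau$ be the flow of $Z$ for time $\log\tau$. The function $\ell_j=1-r_j/a_j$ satisfies $Z\ell_j=\ell_j$. We extend it by this equation to the union $\widehat U_j$ of $\operatorname{int}U_j$ and its backward flow. Then $r_j=a_j(1-\ell_j)$ generates a circle action on $\widehat U_j$, whose orbits are contractible in $M$. The extended functions Poisson commute where they are defined. We set
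\[
\Sk=M\setminus\bigcup_j\widehat U_j,\qquad \rho=\max_j\ell_j\ \text{ on }M\setminus\Sk,\qquad\rho|_\Sk=0 .
\]
Taking a regularized maximum of the $\log\ell_j$ gives \emph{smoothings} $\tilde\rho\ge\rho$. These are smooth off $\Sk$, satisfy $Z\tilde\rho=\tilde\rho$, and have $\tilde\rho/\rho$ as close to $1$ as we wish.

\begin{definition}
Let $\A$ be the space of smooth functions on $M$ that are locally constant near $\Sk$ and are locally functions of the $\ell_j$ elsewhere. A compact set $A$ is \emph{saturated} if, for each neighbourhood $O$ of $A$, some $F\in\A$ with values in $[0,1]$ vanishes near $A$ and equals $1$ outside $O$.
\end{definition}

Any two elements of $\A$ Poisson commute. The sets $K_\sigma$ are saturated.

Fix $0<\delta\le1/2$ with $\delta a_j\le R/4$ for all $j$. For $0<\tau<1$, put
\[
W_j=\{\ell_j>1-\delta\}\subset U_j,\qquad W_j^\tau=\Phi_\tau(W_j\cap X)=\{\ell_j>\tau(1-\delta),\ \rho<\tau\}.
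\]
These open sets are exhausted by saturated sets of the form $\{\ell_j\ge c\}$ and $\{\ell_j\ge c,\ \tilde\rho\le c'\}$, respectively.

\subsection{Quantum cohomology}
Let $\Lambda_0$ be the ring of series $\sum c_iT^{\mu_i}$ with $c_i\in\kk$ and $0\le\mu_i\to\infty$. Its maximal ideal is $\Lambda_{>0}$ and its fraction field is $\Lambda$. In the quantum product, a class $\mathsf a$ has weight $T^{\omega(\mathsf a)}$. By monotonicity, $\bigoplus_iT^{-2\kappa i}H^{2i}(M;\kk)$ is a finite-dimensional commutative $\kk$-subalgebra of $QH$. It contains the classes $T^{-2\kappa}[D_j]$ and the idempotents. Let $m$ be its dimension. For each primitive idempotent $e$ there are then $d_j(e)\in\kk$ with
\begin{equation}\label{E:nilpotent}
\big([D_j]-d_j(e)T^{2\kappa}\big)^{m}*e=0 .
\end{equation}
The class $[D_j]$ is invertible on $e*QH$ exactly when $d_j(e)\neq0$.

\section{The Floer complexes}\label{S:complex}

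Our convention is $\omega(X_H,\cdot)=dH$, and Floer's equation is
\[
\partial_su+J(\partial_tu-X_H)=0,
\]
with input at $s=-\infty$. The \emph{energy} of a solution is
\[
\En(u)=\int u^*\omega+\int H_{\mathrm{out}}\,dt-\int H_{\inn}\,dt=\iint\big(|\partial_su|^2+\partial_sH\big)\,ds\,dt .
\]
For nondegenerate $H$, the complex $CF(H)$ is the free $\Lambda_0$-module on the contractible $1$-periodic orbits. All operations count rigid solutions with weight $T^{\En(u)}$. For $0<E\le\infty$, let $HF_E(H)$ be the cohomology of $CF(H)/T^E$, where $T^\infty=0$. There are continuation maps from $H$ to $H'$ whenever $H\le H'$. For a compact set $A$ and a continuous function $f$, define
\begin{equation}\label{E:S}
S_E(A,f)=\varinjlim_{H<f\text{ on }A}HF_E(H),\qquad V_E(f)=S_E(M,f),\qquad V=V_\infty .
\end{equation}
The group $S_E(A,f)$ depends only on $f|_A$. Adding a constant $c\ge 0$ to $f$ does not change it, and the continuation map from $f$ to $f+c$ is multiplication by $T^c$.

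The group $SH_M(A;\Lambda_0)$ of \cite{Var} is the cohomology of the $T$-adically completed telescope of a cofinal sequence of complexes $CF(H)$, with $H<0$ on $A$. It therefore fits in a natural exact sequence
\begin{equation}\label{E:milnor}
0\to{\varprojlim_E}^1S_E(A,0)\to SH_M(A;\Lambda_0)\to\varprojlim_ES_E(A,0)\to0,
\end{equation}
where $E$ is finite and we suppress a degree shift. By definition, $SH_M(A;\Lambda)=SH_M(A;\Lambda_0)\otimes\Lambda$.

We use the following standard facts; see \cite{PSS,MS,Var,TV}.
\begin{enumerate}[(F1)]
\item The PSS map identifies $V(f)\otimes\Lambda$ with $QH$, compatibly with continuation. We say that $x\in V(f)$ \emph{represents} its image in $QH$.
\item For a $C^2$-small Morse function $f$, the complex $CF(f)$ is the Morse cochain complex, with weights given by the increase of $f$. If $f>0$, then $1$ is represented by $1_f=\sum T^{f(p)}p$, summed over the local minima. For a constant $c$, the module $V(c)=T^{-c}H^*(M;\Lambda_{>0})\subset QH$ is torsion-free, and $V_E(c)=V(c)/T^E$.
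\item For saturated $A$ and $f,f'\in\A$, there is a pair-of-pants product
\[
S_E(A,f)\otimes S_E(A,f')\to S_E(A,f+f').
\]
It is compatible with continuation, restriction and the quantum product. Multiplication by the class of $1$ in $V(c)$, $c>0$, is continuation.
\end{enumerate}
The product uses Hamiltonian terms $H_1\beta_1+H_2\beta_2$, with $H_i\in\A$ and closed $1$-forms $\beta_i$ on the pair of pants. These have zero curvature. The strict inequality in \eqref{E:S} leaves room to perturb them while keeping the curvature non-negative.

In this notation, the usual spectral invariant is
\[
c(e,H)=\inf\{c\in\R: e\text{ is represented in }V(c-H)\}.
\]

\section{Low energy moduli spaces}\label{S:low}

\subsection{Barriers}

\begin{definition}
A \emph{barrier} is a $C^2$-small function $B\ge0$ on $M$, together with an interval $[b,b']$ of regular values, $b>0$. Its \emph{domain} is $\Omega=\{B\le b'\}$ and its \emph{shell} is $\{b\le B\le b'\}$. A neighbourhood of $\Omega$ may come with a circle action that preserves $B$ and is generated by a function $r$. Otherwise we put $r=0$.

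A Hamiltonian \emph{respects} the barrier if on the shell it equals $kr+cB+\text{const}$, with $k\in\Z$ and $c\in\{1,2\}$.
\end{definition}

We use one fixed invariant almost complex structure on the shell. Continuation maps keep $k$ and $c$ fixed there, and products have $c=1$ at both inputs. Sufficiently small perturbations of these data are allowed.

If $\phi_t$ is the flow of $-r$, define the \emph{twist} of $H$ on $\Omega$ by
\[
H^\sharp(t,y)=-r(y)+H(t,\phi_{-t}y).
\]
The substitution $u(s,t)\mapsto\phi_tu(s,t)$ identifies the orbits and solutions for $H$ in $\Omega$ with those for $H^\sharp$. It preserves energies and linearized operators, and hence signs \cite{Sei}. The same holds on the pair of pants, using a map to $S^1$ of degree $1$ at the first input and at the output, and of degree $0$ at the second input.

The next lemma is a version of a familiar crossing estimate; compare \cite{Ush}.

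\begin{lemma}\label{L:barrier}
There is $\epsilon>0$, depending only on the data on the shell and not on $k$, such that no solution of energy less than $\epsilon$ meets $\{B=(b+b')/2\}$.
\end{lemma}

\begin{proof}
By twisting we may assume $k=0$. Suppose that $u_\nu(z_\nu)$ lies on this hypersurface, while the energies and the perturbations tend to zero. A subsequence of the pointed domains converges, either to the given surface or to a cylinder. The usual rescaling argument bounds the derivatives of $u_\nu$ at points mapped to a smaller shell, and it uses only the data on the shell. So $u_\nu$ converges near $z_\nu$ to a solution of zero energy. Along this solution $B$ is constant, so the convergence propagates to the whole limit domain. A loop around an end then gives a closed orbit of $X_B$ in the shell, of period $1$ or $2$. This is impossible, since $B$ is $C^2$-small and has no critical points there.
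\end{proof}

Consequently $CF(H)/T^\epsilon$ is the direct sum of an \emph{inner} complex, generated by the orbits in $\Omega$, and an \emph{outer} complex. Continuation maps and their homotopies are block diagonal, and the product of an inner and an outer element is zero. We will use two further consequences.
\begin{enumerate}[(B1)]
\item If $H'\ge H+\epsilon$ on $\{B\ge b\}$, then continuation vanishes on the outer complex. Indeed, a solution staying in that region has energy at least $\epsilon$.
\item If $H'\ge H$ and the two agree on $\Omega$, then continuation is the identity on the inner complex, for data that are independent of $s$ on $\Omega$.
\end{enumerate}

The following is a special case of the Mayer--Vietoris principle of \cite{Var}.

\begin{lemma}\label{L:MV}
Let $O_1,O_2$ be disjoint compact sets and let $H_i^-\le H_i^+$ be smooth functions supported in $O_i$. Write $H^{\pm\pm}=c+H_1^\pm+H_2^\pm$, with $c$ constant. Then
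\[
V(H^{--})\to V(H^{+-})\oplus V(H^{-+})\to V(H^{++})
\]
is exact, where the second map is the difference of the continuation maps.
\end{lemma}

\begin{proof}
There are arbitrarily small barriers that separate $O_1$ from $O_2$. So we can approximate the four Hamiltonians from below by nondegenerate ones that respect a common barrier. We can also arrange that they depend only on the first sign in $\Omega$, and only on the second sign outside $\Omega$.

Form the total complex of the square of continuation maps and its homotopy. Modulo $T^\epsilon$ it is the sum of an inner and an outer square. In each of these, two parallel edges are isomorphisms, by (B2) and its outer analogue. The total complex is finitely generated and free over the local ring $\Lambda_0$, and acyclic modulo $T^\epsilon$. Hence it is acyclic. This gives exactness for the approximations, and we pass to the direct limit.
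\end{proof}

\subsection{Multiplication by a twisted unit}

\begin{definition}
Let $A$ be saturated and $G\in\A$. A class $x\in V(G)$ is \emph{$(\epsilon,\eta)$-invertible on $A$} if multiplication by $x$,
\[
S_\epsilon(A,c+kG)\to S_\epsilon(A,c+(k+1)G),
\]
has kernel and cokernel annihilated by $T^\eta$, for all constants $c$ and integers $k\ge0$.
\end{definition}

\begin{lemma}\label{L:twist}
Let $B\in\A$ be a barrier that vanishes near a saturated set $A$, with $\Omega\subset\widehat U_j$ and $r=r_j$. Let $\epsilon$ be as in Lemma \ref{L:barrier}. Let $f$ be a Morse perturbation of $B+\eta/2$, with $0<f<B+\eta$. Suppose that $H<G$, where $G\in\A$, and that on $\Omega$
\[
H=f^\sharp,\qquad G=-r+B+\eta .
\]
If the inner part of $x\in HF_\infty(H)$ is $\pm(1_f^{\inn})^\sharp$ modulo $T^\epsilon$, then $x$ is $(\epsilon,\eta)$-invertible on $A$.
\end{lemma}

\begin{proof}
On $A$, the function $w=c+kG$ equals $-kr$ plus a constant. Compute $S_\epsilon(A,w)$ with a cofinal sequence of Hamiltonians that respect the barrier and increase by at least $\epsilon$ on $\{B\ge b\}$ at each step. By (B1), only the inner complexes survive in the limit. The same is true for the other groups below. Twisting therefore gives an isomorphism
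\[
\sharp\colon S_\epsilon(A,w+\eta)\to S_\epsilon(A,w+\eta-r)=S_\epsilon(A,w+G).
\]
The pairs of pants of energy less than $\epsilon$ with inner ends lie in $\Omega$. Twisting them shows that $x\cdot y=\pm(1_f\cdot y)^\sharp$ for all $y\in S_\epsilon(A,w)$. By (F3), $y\mapsto1_f\cdot y$ is the continuation map from $w$ to $w+\eta$, which is multiplication by $T^\eta$.
\end{proof}

\section{Lifting the divisor classes}\label{S:lift}

\subsection{Statement of the lifting result}

\begin{proposition}\label{P:lift}
There is a constant $C_0$, depending only on $n$, $\kappa$ and the $\lambda_j$, with the following properties.
\begin{enumerate}[(i)]
\item Let $A$ be a saturated subset of $W_j$, or of some $W_j^\tau$. There is $\epsilon>0$ such that, for all small $\eta>0$, the class $[D_j]$ has a representative $x\in V(G)$ that is $(\epsilon,\eta)$-invertible on $A$. Here $G\in\A$ satisfies $|G|\le C_0$, and $G=-r_j+\eta$ near $A$.
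\item If $0\le\sigma<\tau<1$, then $[D_j]$ is represented in $V(G)$ for some $G\in\A$ with $|G|\le C_0$ and $G=-(1-\tau)a_j$ near $K_\sigma$.
\end{enumerate}
\end{proposition}

The proof has three steps.
\begin{itemize}
\item Section \ref{S:disc} bounds from below the area of a holomorphic disc centred on $D_j$, by splitting it into horizontal and vertical parts.
\item Section \ref{S:tube} uses this bound to construct the representative on $U_j$, and finds its leading term.
\item Section \ref{S:deflate} carries the result towards the skeleton, by changing the symplectic form and using an index inequality.
\end{itemize}
The last step is needed because, when the components of $D$ intersect, $U_j$ need not extend to a disc bundle of radius $a_j$.

We fix $j$, and write $r=r_j$ and $\theta=\theta_j$. Let $J_0$ be adapted and of bundle type on $U_j$. Choose a smooth function $\psi$ on $[0,\infty)$ with $0\le\psi'\le1$, such that $\psi(s)=s$ for $s\le R/2$ and $\psi$ is a constant $\psi_\infty$ for $s\ge3R/4$. Define $g\in\A$ by $g=\psi(r)$ on $U_j$ and $g=\psi_\infty$ elsewhere.

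\subsection{An inequality for holomorphic discs}\label{S:disc}

\begin{lemma}\label{L:disc}
If $u$ is a $J_0$-holomorphic map from the closed unit disc to $M$, with $u(0)\in D_j$, then
\[
\int_0^1g\big(u(e^{2\pi it})\big)\,dt\le\int u^*\omega .
\]
\end{lemma}

\begin{proof}
On $u^{-1}(U_j)$, the projection $\pi_j\circ u$ is holomorphic, and $u$ is a holomorphic section $v$ of the pulled-back line bundle. The claim is trivial if $u$ lies in $D_j$, so we assume that the zeros of $v$ are isolated. By continuity we may assume that none lies on the boundary.

Write $r$ also for $r\circ u$. Set $h=\pi|v/z|^2\ge r$, $dt=d\arg z/2\pi$ and $d^c=-\frac1{4\pi}d(\cdot)\circ i$. Then $u^*\theta=d^c\log r$ and $u^*\theta-dt=d^c\log h$. The form
\[
\mu=(\psi(h)-\psi_\infty)\,d^c\log h-(\psi(r)-\psi_\infty)\,d^c\log r
\]
vanishes where $r\ge3R/4$, and we extend it by zero outside $u^{-1}(U_j)$. On $u^{-1}(U_j)$, away from the zeros of $v$,
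\begin{multline*}
u^*\omega+d\mu=u^*\pi_j^*\omega+\big(r-\psi(r)+\psi(h)\big)u^*d\theta\\
+(1-\psi'(r))\,dr\wedge d^c\log r+\psi'(h)\,dh\wedge d^c\log h .
\end{multline*}
The coefficient of $u^*d\theta$ lies in $[0,R]$, so the first line is non-negative by our choice of $R$. The second line is also non-negative. Thus $u^*\omega+d\mu\ge0$ on the whole disc.

The integral of $\mu$ over a small circle around a zero of $v$ tends to $\psi_\infty$ if the zero is at $z=0$, and to $0$ otherwise. On the unit circle, $h=r$ and $\mu=(\psi_\infty-g(u))\,dt$. Stokes' theorem gives $\int d\mu=-\int g(u)\,dt$, as required.
\end{proof}

\subsection{The leading term near the divisor}\label{S:tube}

Let $H>-g$ be nondegenerate. The PSS image of $[D_j]$ counts rigid solutions $u\colon\C\to M$ with $u(0)\in D_j$. In the coordinates $z=e^{2\pi(s+it)}$, the Hamiltonian term is $\beta(s)H\,dt$, where $\beta$ increases from $0$ to $1$ on an interval $[0,w]$. We call the data \emph{special} if $J=J_0$ for $s\le1$ and $w$ is small. In this subsection we use integer coefficients.

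\begin{lemma}\label{L:canonical}
For regular data close to special data, all these planes have positive energy. They define a class $x_H\in HF_\infty(H)$ that represents $[D_j]$, is independent of the choices, and is preserved by continuation maps.
\end{lemma}

\begin{proof}
First take special data. Let $\gamma=\min(H+g)>0$, let $\mathsf L$ be a Lipschitz constant of $g$, and let $\En_1$ be the integral of $|\partial_su|^2$ over $0\le s\le w$. For $s$ in this interval, Lemma \ref{L:disc} and the Cauchy--Schwarz inequality give
\[
\int_0^1g(u(s,t))\,dt\le\int_{|z|\le1}u^*\omega+\mathsf L\sqrt{w\En_1}.
\]
It follows that
\[
\En(u)\ge\int_{|z|\le1}u^*\omega+\En_1+\iint\beta'H\ge\gamma+\En_1-\mathsf L\sqrt{w\En_1}\ge\gamma-\mathsf L^2w/4,
\]
which is positive for small $w$. A stable solution with a sphere bubble has energy at least $2\kappa+\min H>0$, wherever the marked point lies. Floer cylinders add non-negative energy. Thus all broken stable solutions have positive energy. By Gromov--Floer compactness, so do all solutions for nearby data.

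The same estimate holds if the Hamiltonian goes on increasing for $s\ge w$. It therefore applies to the homotopies that compare two choices, and to those that absorb a continuation map into the plane.
\end{proof}

\begin{lemma}\label{L:leading}
Let $B$ be an invariant barrier, with $\Omega\subset\{r<R/4\}$, that is constant on $\{r\ge R/4\}$ and outside $U_j$. There is $\epsilon>0$ with the following property. If $f>0$ is a Morse function close to $B$, and $H>-g$ equals $f^\sharp$ on $\Omega$, then the inner part of $x_H$ is $\pm(1_f^{\inn})^\sharp$ modulo $T^\epsilon$.
\end{lemma}

\begin{proof}
Fix a barrier $B_1$ that is a non-decreasing function of $r$, vanishes for $r\le R/4$, and has shell $\{R/3\le r\le R/2\}$. Let $\Omega_1$ be its domain. Choose $\epsilon<\kappa$ as in Lemma \ref{L:barrier} for both barriers. We may assume that $B_1+\epsilon<R/8$.

\emph{Step 1.} Let $h>0$ be a Morse function on $D_j$ with a single local minimum $p$. On $\Omega_1$ put $f_1=B_1+\eta_1(r+\pi_j^*h)$, with $\eta_1>0$ very small. Let $H_1>-g$ equal $f_1^\sharp=-r+f_1$ on $\Omega_1$, and be close to $-g+B_1$ elsewhere.

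The inner orbits are the critical points $q$ of $h$, and the normal slope at them lies in $(-1,0)$. A plane ending at $q$, in the class $\mathsf a$, has energy $f_1(q)+\omega(\mathsf a)$. After imposing $u(0)\in D_j$, it has index $\ind_h(q)+2c_1(\mathsf a)$. If the plane is rigid and its energy lies in $[0,\epsilon)$, then $\omega(\mathsf a)=0$, so $c_1(\mathsf a)=0$ and $q=p$. Hence the inner part of $x_{H_1}$ is $\nu\,(1_{f_1}^{\inn})^\sharp$ for some $\nu\in\Z$.

\emph{Step 2.} We show that $\nu=\pm1$. Raise $H_1$ by $\epsilon$ on $\{r\ge R/3\}$, without changing it on $\{r\le R/4\}$, to get $H_2$. By (B1), the class $x_{H_2}$ is divisible by $\nu$ modulo $T^\epsilon$.

Next take a $C^2$-small Morse function $H_3=-\delta_1g+f_3+\eta_3$. Here $\delta_1>0$ is small, $f_3\ge0$ is much smaller and equals a multiple of $\pi_j^*(h-h(p))$ near $D_j$, and $\eta_3>0$ is smaller still. The point $p$ has index $2$ and value $\eta_3$. The other critical points on $D_j$ have larger index, and those off $D_j$ have negative value. Choose $\epsilon'\le\epsilon$ less than the distance from $H_3(p)$ to the other critical values, and take $\eta_3<\epsilon'$. If $\eta_1$ is small enough, then $H_3\ge H_2$.

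Counting index and energy as in Step 1 gives $x_{H_3}=\nu'T^{\eta_3}p$ modulo $T^\kappa$. The Morse cocycle $p$ is Poincar\'e dual to $\pm D_j$. Since $x_{H_3}$ represents $[D_j]$, which is not a torsion class, $\nu'=\pm1$. The generator $p$ splits off modulo $T^{\epsilon'}$, and $x_{H_3}$ is the image of $x_{H_2}$. So $\nu$ divides $\nu'$.

\emph{Step 3.} Take a Morse function $f'$ close to $B+B_1$ and equal to $f$ on $\Omega$. For small $\eta_1$ we have $f'\ge f_1$. Extend $(f')^\sharp$ from $\Omega_1$ to a Hamiltonian $H_4\ge H_1$. Twisting commutes with continuation in $\Omega_1$, and continuation sends $1_{f_1}$ to $1_{f'}$. So the inner part of $x_{H_4}$ for $B_1$ is the twist of that of $\pm1_{f'}$. Its inner part for $B$ is therefore $\pm(1_f^{\inn})^\sharp$. Finally, continue both $H$ and $H_4$ to a common upper bound that equals $f^\sharp$ on $\Omega$, and apply (B2).
\end{proof}

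\subsection{Index inequalities and deflation}\label{S:deflate}

Fix $\tau\in(0,1)$ and a compact set $K\subset\{\rho<\tau\}$. Choose a smoothing $\tilde\rho$ and numbers $b_1<b_2<1$ such that $K$ lies in the interior of $X_1=\{\tilde\rho\le\tau b_1\}$. Let $\chi$ be a function with $\chi'>0$, equal to $s/\tau$ for $s\le\tau b_1$ and to $s$ for $s\ge b_2$. Moving points along $Z$ gives a diffeomorphism $\Psi$ of $M$ with $\tilde\rho\circ\Psi=\chi(\tilde\rho)$. It equals $\Phi_\tau^{-1}$ on $X_1$ and is the identity near $D$. Put
\[
\omega'=\tau\Psi^*\omega .
\]
Then $\omega'=\omega$ on $X_1$, and $\omega'=\tau\omega$ on $\{\tilde\rho\ge b_2\}$. On the collar between these sets, $\omega=d(\tilde\rho\,\alpha)$ and $\omega'=d(\tau\chi(\tilde\rho)\,\alpha)$, where $\alpha=\vartheta/\tilde\rho$. Hence an adapted almost complex structure that is of contact type on the collar, and tames $\omega$ elsewhere, is tamed by both forms.

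Section \ref{S:tube} applies to $(M,\omega')$, with the tube $\Psi^{-1}(U_j)$, the function $r'=\tau r\circ\Psi$ and the function $g'=\tau g\circ\Psi$. On the part of this tube in $X_1$,
\begin{equation}\label{E:r}
r=r'+(1-\tau)a_j .
\end{equation}

Call a nondegenerate $H$ \emph{admissible} if, outside the interior of $X_1$, it is the sum of $L=2\kappa n+2$ and a $C^2$-small Morse function. We require this function to be affine in $\tilde\rho$ on the collar, and to have Hamiltonian vector field tangent to each $D_i$. The last condition only asks that its differential vanish on the normal bundles, so such Morse functions exist.

For admissible $H$, the vector field $X_H$ is also Hamiltonian for $\omega'$. We normalize its Hamiltonian $H'$ by $H'=H+(1-\tau)a_j$ on $X_1$. With an almost complex structure tamed by both forms, $CF(H)$ and $CF(H')$ count the same cylinders, with different weights. Write $\En$ and $\En'$ for the two energies. By \eqref{E:stokes}, a plane that ends in $X_1$ satisfies
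\begin{equation}\label{E:energies}
\En(u)=\En'(u)+(1-\tau)\big(\iota(u)-a_j\big).
\end{equation}

\begin{lemma}\label{L:deflate}
Let $H$ be admissible, with $H'>-g'$. For suitable data, the planes that define $x_{H'}$ satisfy $\En\ge0$. Weighted by $T^{\En}$, they give a cycle $x\in CF(H)$ that represents $[D_j]$.
\end{lemma}

\begin{proof}
Choose special data for $\omega'$ that are adapted everywhere, and are tamed by both forms on the cylindrical end. After a perturbation supported in $X$, all planes and cylinders not contained in $D$ are regular. We can also arrange that such planes of index $0$ have $u(0)\notin D$. Here and below, the index is taken before imposing the constraint at $0$.

Suppose that regular data arbitrarily close to these admit rigid planes with $\En<0$. These have index $2$ and, by monotonicity, bounded energy $\En'$. So they converge to a broken stable solution of total index $2$ with $\En<0$. Its cylinders have $\En\ge0$ and its spheres have positive area.

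We claim that all the orbits in this solution lie in $X_1$. If not, let $q$ be the first one that does not. It is a critical point of the small Morse function. The plane and the cylinders before $q$, without their bubbles, form a spherical class $\mathsf a$, and
\[
\En\ge H(q)+\omega(\mathsf a).
\]
If the plane lies in $D$, then it ends at $q$. As $H'$ is almost constant on $D$, the energy identity gives $\omega(\mathsf a)\ge0$. Otherwise all the pieces before $q$ are regular. Then $\ind(q)+2c_1(\mathsf a)\ge0$, so $\omega(\mathsf a)\ge-2\kappa n$. In both cases $\En>0$, which proves the claim.

Thus the plane and the cylinders are regular, and they meet each $D_i$ non-negatively. If there are no bubbles, the plane meets $D_j$ at $0$, so the total $\iota$ is at least $a_j$. If there are bubbles, the index count leaves only one possibility: a plane $u$ of index $0$ and a single sphere of Chern number $1$. Since $u(0)\notin D$, the sphere is attached at $0$ and carries the marked point. It meets $D_j$ and is not contained in $D$, so again $\iota\ge a_j$. By \eqref{E:energies} and Lemma \ref{L:canonical}, $\En\ge\En'>0$. This is a contradiction.

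Both weights are additive under gluing, so the count with weights $T^\En$ is a cycle. Deform the almost complex structure on the plane, through structures tamed by $\omega'$, to one tamed by both forms. The resulting chain homotopy is a finite sum by monotonicity, and it is valid over $\Lambda$ with either weight. It joins $x$ to the usual PSS cycle of $[D_j]$ for $\omega$.
\end{proof}

\subsection{Proof of Proposition \ref{P:lift}}

For (i), choose a barrier $B\in\A$ that vanishes near $A$ and is constant outside a compact subset of the given open set. We can take $\Omega$ inside that set. Let $f$ be a Morse perturbation of $B+\eta/2$. If $A\subset W_j$, take $G=-g+B+\eta$, and take $H<G$ with $H>-g$ and $H=f^\sharp$ on $\Omega$. The result then follows from Lemmas \ref{L:leading} and \ref{L:twist}.

Now let $A\subset W_j^\tau$. Deflate as in Section \ref{S:deflate}, with $K$ containing $\Omega$ and the support of $dB$. We may assume that $B$ is $C^2$-small for both forms and that $f<\tau\kappa$. Choose $G\in\A$ that equals $-r+B+\eta$ near $\Omega$ and interpolates, inside $W_j^\tau\cap X_1$, to the constant $L+\eta$. Let $H<G$ be an admissible perturbation of $G-\eta/2$ that equals $f^\sharp$ on $\Omega$.

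By \eqref{E:r}, we have $H'>-g'$, and on $\Omega$ the function $H'$ is the twist of $f$ by $r'$. Lemma \ref{L:leading}, applied to $(M,\omega')$, determines the inner part of $x_{H'}$ modulo $T^\epsilon$. Here $\epsilon<\tau\kappa$ can be chosen independently of $\eta$.

Compare $x_{H'}$ with the cycle $x$ of Lemma \ref{L:deflate}. An inner orbit is the twist of a critical point $p$ of $f$. It bounds a disc in a fibre of $\Psi^{-1}(U_j)$, for which $\iota=a_j$ and $\En=\En'=f(p)$. Any other plane $u$ ending at this orbit differs from the disc by a spherical class $\mathsf a$, and
\[
\En(u)=f(p)+\omega(\mathsf a),\qquad\En'(u)=f(p)+\tau\omega(\mathsf a).
\]
Since $\omega(\mathsf a)\in2\kappa\Z$, either energy can lie in $[0,\epsilon)$ only if $\omega(\mathsf a)=0$, and then the two agree. The inner complexes also agree, because $\omega'=\omega$ on $\Omega$. So the inner part of $x$ is $\pm(1_f^{\inn})^\sharp$, and Lemma \ref{L:twist} applies.

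For (ii), choose $\tau'\in(\sigma,\tau)$, and deflate with parameter $\tau'$ and $K=K_\sigma$. Let $G\in\A$ equal $-(1-\tau)a_j$ near $K_\sigma$ and increase, inside $X_1$, to a constant slightly larger than $L$. Let $H<G$ be admissible and close to $G$. Then $H'>0$, and Lemma \ref{L:deflate} gives the required class.

In all cases we can take $C_0=L+\max_ja_j+2\kappa+1$. \qed

\section{Monotonicity and the skeleton}\label{S:proofs}

We now combine Proposition \ref{P:lift} with the relation \eqref{E:nilpotent}. Fix a primitive idempotent $e$. Call a saturated set $A$ \emph{negligible} if one of the following holds:
\begin{enumerate}[(a)]
\item for some $j$, the set $A$ lies in $W_j$ or in some $W_j^\tau$, and $\ell_j>\sigma(e)$ on $A$;
\item $A=K_\sigma$ with $\sigma<\sigma(e)$.
\end{enumerate}

\subsection{Vanishing on negligible sets}

\begin{lemma}\label{L:vanish}
There is a constant $C_1$ such that $e\in V(C_1)$ maps to zero in $S_E(A,C_1)$, for every negligible $A$ and every $E<\infty$.
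\end{lemma}

\begin{proof}
In case (a), use the given $j$. In case (b), choose $j$ with $d_j(e)\neq0$ and $\sigma(e)=1-2/\lambda_j$. Put $d=d_j(e)$ and $a=[D_j]-dT^{2\kappa}$. We first find $\epsilon>0$ such that, for all small $\eta$, the class $a$ has an $(\epsilon,\eta)$-invertible representative $x\in V(G)$ with $|G|\le C_0$.

In case (a) with $d=0$, this is Proposition \ref{P:lift}(i). If $d\ne0$, then $\ell_j>\sigma(e)\ge1-2/\lambda_j$ on $A$, so $r_j<2\kappa$ there. Shrink $\epsilon$ so that $r_j<2\kappa-2\epsilon$ on $A$; the proof of Lemma \ref{L:twist} applies equally to the smaller value. Raise $G$ away from $A$ so that $G>-2\kappa+\epsilon$ everywhere. The class $T^{2\kappa}$ is then represented in $V(G-\epsilon)$. Its image in $V(G)$ is divisible by $T^\epsilon$, so it acts by zero on the groups $S_\epsilon$. Hence subtracting $dT^{2\kappa}$ preserves invertibility.

In case (b), choose $\tau\in(\sigma,\sigma(e))$ and put $\epsilon=(1-\tau)a_j-2\kappa>0$. Raise the function in Proposition \ref{P:lift}(ii) to a function $G>-2\kappa$ that equals $-2\kappa+\eta$ near $A$. Now the representative of $[D_j]$ acts by zero on the groups $S_\epsilon$, while $T^{2\kappa}$ acts by $T^\eta$. Since $d\neq0$, we again get an invertible representative.

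Multiplication by $x$ comes from chain maps over $\Lambda_0$. It therefore commutes with the long exact sequences relating $S_E$, $S_{E+\epsilon}$ and $S_\epsilon$. By induction and the five lemma, for $E$ a multiple of $\epsilon$, the maps
\[
x\cdot\colon S_E(A,c+kG)\to S_E(A,c+(k+1)G)
\]
have kernel and cokernel annihilated by $T^{N_E\eta}$. The number $N_E$ depends only on $E/\epsilon$. It suffices to treat such $E$, and we choose $\eta$ with $mN_E\eta\le1$.

The idempotent $e$ is represented in $V(c)$ for $c=2\kappa n+1$. Multiply it $m$ times by $x$, to get $y\in V(c+mG)$. By \eqref{E:nilpotent}, $y$ represents zero, so it vanishes in the torsion-free module $V(c+mC_0)$. Continuing further to $c+mG+2mC_0$ shows that $T^{2mC_0}y=0$. Cancelling the $m$ factors of $x$ gives $T^{2mC_0+1}e=0$ in $S_E(A,c)$. We take $C_1=c+2mC_0+1$.
\end{proof}

\begin{lemma}\label{L:support}
If $F\ge0$ is smooth and supported in a negligible set $A$, then $e$ is represented in $V(C_1-F)$.
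\end{lemma}

\begin{proof}
Take $E>\max F$. By Lemma \ref{L:vanish}, $e$ vanishes in $V_E(C_1+F')$ for some $F'\ge0$ that is zero near $A$. Its image in $V(C_1+F')$ is thus divisible by $T^E$. So it comes from $V(C_1+F'-E)$, and hence from $V(C_1+F'-F)$. The supports of $F$ and $F'$ are disjoint. Lemma \ref{L:MV} gives a class in $V(C_1-F)$ that maps to $e\in V(C_1)$.
\end{proof}

\subsection{Proof of Theorem \ref{T:heavy}}

Put $\tau_k=(1-\delta/2)^k$ for $k\ge1$. A point with $\rho=\ell_j>0$ lies in $W_j$ or in some $W_j^{\tau_k}$. Moreover, $W_j^{\tau_k}$ and $W_j^{\tau_{k'}}$ are disjoint when $|k-k'|\ge3$.

After adding a constant, assume that the maximum of $H$ on $\{\rho=\sigma(e)\}$ is $0$. The compact set $\{H\ge1\}$ misses this level, so it is covered by the interiors of finitely many negligible sets. We need at most one such set in each $W_j$, one in each $W_j^{\tau_k}$, and one of type (b). Choose non-negative functions $F_\alpha\in\A$, supported in these sets, with $H\le1+\sum F_\alpha$.

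For fixed $j$, the functions belonging to the sets $W_j^{\tau_k}$ with $k$ in one residue class modulo $3$ have disjoint supports. Let $F$ be their sum. By Lemma \ref{L:support}, $e$ is represented in each $V(C_1-F_\alpha)$. These representatives have the same image in the torsion-free module $V(C_1)$. Applying Lemma \ref{L:MV} repeatedly shows that $e$ is represented in $V(C_1-F)$, with the same constant.

We have now grouped the $F_\alpha$ into at most $4N+1$ functions. Multiply the corresponding representatives, using (F3) and $e*e=e$. It follows that $e$ is represented in $V\big((4N+1)C_1-\sum F_\alpha\big)$. Hence
\[
c(e,H)\le(4N+1)C_1+1 .
\]
Applying this bound to $sH$ and letting $s\to\infty$ gives superheaviness. \qed

\subsection{Proof of Theorem \ref{T:SH}}

Let $e_0$ be the sum of the primitive idempotents with $\sigma(e)\le\sigma$, and let $e_1=1-e_0$. Fix $C'$ larger than $C_1$ and than the constant in Theorem \ref{T:heavy}. The group $S_E(K_\sigma,0)$ is the direct limit of the groups $V_E(F)$, over non-negative $F\in\A$ that vanish near $K_\sigma$. Let
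\[
\mathrm{res}\colon V_E(0)\to S_E(K_\sigma,0)
\]
be the restriction map. We let $e_0$ and $e_1$ act through their representatives in $V(C')$, and identify groups whose weights differ by a constant. The sum of the two actions is then $T^{C'}$.

By Lemma \ref{L:vanish}, $e_1$ acts by zero on $S_E(K_\sigma,0)$. By Theorem \ref{T:heavy}, $e_0$ has a representative in $V(C'-F)$ for every $F$ as above. Multiplication by this representative is a map
\[
\mu_F\colon V_E(F)\to V_E(C')\cong V_E(0).
\]
By (F3), its composition with the continuation map $V_E(0)\to V_E(F)$, in either order, is the action of $e_0$. Therefore $e_0$ annihilates both the kernel and the cokernel of $\mathrm{res}$.

Put $P=(e_0*QH)\cap H^*(M;\Lambda_{>0})$. The preceding paragraph shows that the maps
\[
P/T^EP\to S_E(K_\sigma,0)
\]
have kernel and cokernel annihilated by a power of $T$ that is independent of $E$. They therefore induce isomorphisms on $\varprojlim$ and on $\varprojlim^1$ after tensoring with $\Lambda$. The tower $P/T^EP$ has limit $P$ and vanishing $\varprojlim^1$. By \eqref{E:milnor}, restriction maps $e_0*QH=P\otimes\Lambda$ isomorphically onto $SH_M(K_\sigma;\Lambda)$. It vanishes on $e_1*QH$, since $e_1$ acts by zero on every $S_E(K_\sigma,0)$. For $\sigma=0$ we have $K_0=\Sk$ and $e_0*QH=QH_\crit$. \qed

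\end{document}
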